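\documentclass[a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\ud}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\ff}{\mathfrak f}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Soliton resolution for the 2d singular Hartree equation]{Large-data soliton resolution for the 2d defocusing Hartree equation with a point interaction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
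We determine the long-time behaviour of all finite-energy solutions to the two-dimensional defocusing Hartree equation with a point interaction, for long-range potentials that vary slowly on the length scale of the point interaction. This class contains the Riesz potentials of small exponent, for every point interaction, and the Rytova--Keldysh screened Coulomb potential, for strong point interactions. With no condition on the size, symmetry or decay of the initial datum, the solution splits into a single standing wave and a remainder that vanishes in $L^p$ for $2<p<\infty$. The mass that stays bound never exceeds a critical value. The main step is the classification of the invariant probability measures of the flow. It combines an ionisation bound, obtained from an exponentially weighted virial identity, with a virial estimate around a profile computed from the measure itself.
\end{abstract}

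\maketitle

\section{Introduction and main results}

This paper concerns the behaviour as $t\to+\infty$ of the solutions to the defocusing Hartree equation with a point interaction,
\begin{equation}\label{eq}
\ii\partial_t\psi=-\Delta_\alpha\psi+(w*|\psi|^2)\psi\,,\qquad (t,x)\in\R\times\R^2 .
\end{equation}
Here $w\ge0$ is a radial potential and $-\Delta_\alpha$, $\alpha\in\R$, is the Laplacian with a zero-range interaction at the origin. The equation is a mean-field model for a planar gas of mutually repelling bosons around a point-like impurity.

Georgiev, Michelangeli and Scandone \cite{GMS} showed that \eqref{eq} generates a global flow with bounded orbits in the energy space. The next question is what these orbits do. The operator $-\Delta_\alpha$ always has a negative eigenvalue, so the impurity can retain part of the gas in spite of the repulsion. One expects the retained part to relax to a standing wave while the rest disperses. This is the soliton resolution conjecture for \eqref{eq}.

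For the three-dimensional Hartree model of an atom, Lenzmann and Lewin conjectured that every weak limit point of every solution is a standing wave, and that the mass near the nucleus is eventually bounded by the maximal mass of a standing wave \cite[Conjectures 1 and 2]{LL}. They proved a time-averaged bound with a larger constant. For Schr\"odinger equations in general, resolution of large solutions is known chiefly in the presence of integrability or self-duality, as in \cite{DP,KKO}; see \cite{HJW} for a recent account. Tao \cite{T07,T08} constructed compact attractors in high dimension, without identifying their elements. For Klein--Gordon equations with a non-linearity concentrated at a point, attraction to solitary waves goes back to \cite{KK}. For a one-dimensional delta potential, small solutions are described in \cite{CM}.

For point interactions in the plane, the literature deals mostly with local non-linearities. It covers focusing ground states and their orbital stability \cite{ABCT,FGI}, blow-up \cite{FN}, the failure of scattering for low powers \cite{CFN}, and, recently, defocusing standing waves \cite{FOR,IR}. We know of no earlier description of the asymptotics of general global solutions in this setting.

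To state the results, we recall the structure of $H:=-\Delta_\alpha$ from \cite[Chapter I.5]{AGHH} and \cite{FGI}. Its spectrum consists of $[0,\infty)$ and of the simple eigenvalue $e_\alpha=-4e^{-2(2\pi\alpha+\gamma)}$, where $\gamma$ is Euler's constant. Set
\[
\ell:=|e_\alpha|^{-1/2},\qquad G(x):=\tfrac1{2\pi}K_0(|x|/\ell)\,,
\]
so that $G$ is the eigenfunction. The energy space and the quadratic form of $H$ are
\[
H^1_\alpha=\{u=f+qG\,|\,f\in H^1(\R^2),\,q\in\C\}\,,\quad h[u]=\|\nabla f\|^2+\ell^{-2}\big(\|f\|^2-\|u\|^2\big)\,.
\]
The operator domain $H^2_\alpha$ is given by $f\in H^2(\R^2)$ and $f(0)=0$, and there $(H+\ell^{-2})u=(-\Delta+\ell^{-2})f$. The space $H^1_\alpha$ embeds in $L^p$ for $2\le p<\infty$, and the embedding is compact on bounded domains. The mass is $\|u\|^2$, and the energy is
\[
E(u):=h[u]+\tfrac12\mathsf D(|u|^2)\,,\qquad \mathsf D(\sigma):=\int(w*\sigma)\,\sigma\,.
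\]

As in \cite{GMS}, we take $w$ positive, radial and decreasing, with $w\in L^{p_1}+L^{p_2}$ for some $p_1,p_2\in[1,\infty)$. By \cite[Theorem 1.3]{GMS} and time reversal, each $\psi_0\in H^1_\alpha$ then gives a unique solution $\psi\in C(\R;H^1_\alpha)$. It is bounded in $H^1_\alpha$, depends continuously on $\psi_0$, and conserves mass and energy. We further assume that $w\in C^2(0,\infty)$ and that $k(r):=-rw'(r)$ satisfies
\begin{equation}\label{ass}
\begin{aligned}
0\le -rk'(r)&\le k(r) &&\text{for all } r>0\,,\\
-rk'(r)&\le \delta\,k(r) &&\text{for } 0<r\le\ell/\delta\,,
\end{aligned}
\end{equation}
where $\delta\in(0,\frac12]$ is a small absolute constant, fixed in the proofs. Thus $w$ is subharmonic off the origin, decays no faster than the Coulomb potential, and is close to a logarithm at the scale $\ell$. Condition \eqref{ass} is invariant under $w\mapsto cw$, $c>0$, so it puts no limit on the coupling or on the mass. Two examples are the following.
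\begin{itemize}
\item The Riesz potentials $w=c|x|^{-\eta}$ with $0<\eta\le\delta$, for every $\alpha\in\R$.
\item The Rytova--Keldysh potential $w(r)=c\int_0^\infty e^{-s}(r^2+s^2)^{-1/2}\,\ud s$, which is the Coulomb interaction in a thin dielectric layer \cite{CTR}. Here $k(r)=c\int_0^\infty se^{-s}(r^2+s^2)^{-1/2}\,\ud s$. The first line of \eqref{ass} holds and $rk'/k\to0$ as $r\to0$. Hence \eqref{ass} holds for all $\alpha$ below some $\alpha_0$ independent of $c$.
\end{itemize}

Standing waves are the solutions $e^{\ii\omega t}Q$ with $\omega\in\R$, $Q\in H^1_\alpha$ and
\begin{equation}\label{sw}
(H+\omega+w*|Q|^2)\,Q=0\,.
\end{equation}
We call \emph{stationary measure of mass $M>0$} a flow-invariant Borel probability measure carried by a bounded subset of $\{u\in H^1_\alpha\,|\,\|u\|^2=M\}$. Our first result classifies these measures. In particular it excludes periodic and quasi-periodic solutions other than standing waves.

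\begin{theorem}\label{th1}
There is an absolute constant $\delta>0$ such that, under \eqref{ass}, the following holds for some critical mass $m_c\approx|e_\alpha|/w(\ell)$.
\begin{itemize}
\item[(i)] For each $m\in(0,m_c]$, equation \eqref{sw} has a positive radial solution $Q_m$ of mass $m$. Its frequency $\omega_m$ defines a decreasing bijection from $(0,m_c]$ onto $[0,|e_\alpha|)$. Up to a phase, $Q_m$ is the only minimiser of $E$ at mass $m$, and \eqref{sw} has no other non-zero solutions.
\item[(ii)] A stationary measure of mass $M$ exists only if $M\le m_c$, and it is then carried by the circle $\{e^{\ii\theta}Q_M\,|\,\theta\in\R\}$.
\end{itemize}
\end{theorem}

We set $Q_0:=0$ and $\omega_0:=|e_\alpha|$. The main result is the following.

\begin{theorem}\label{th2}
Under the assumptions of Theorem \ref{th1}, let $\psi$ be the solution to \eqref{eq} with an arbitrary datum $\psi_0\in H^1_\alpha$. Then there are $m\in[0,m_c]$ and $\theta\in C^1(\R)$, with $\dot\theta(t)\to\omega_m$, such that as $t\to+\infty$
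\begin{equation}\label{res}
\psi(t)-e^{\ii\theta(t)}Q_m\longrightarrow0\quad\text{weakly in $H^1_\alpha$ and strongly in $L^p(\R^2)$, $2<p<\infty$.}
\end{equation}
\end{theorem}

\begin{corollary}\label{cor}
In Theorem \ref{th2}, $m\le\|\psi_0\|^2$ and $E(Q_m)\le E(\psi_0)$. In particular, $m>0$ if $E(\psi_0)<0$. For every $R>0$,
\[
\lim_{t\to\infty}\int_{|x|\le R}|\psi(t)|^2=\int_{|x|\le R}Q_m^2\;\le\; m_c\,.
\]
Every standing wave, including the one with zero frequency, is asymptotically stable: $m\to m_0$ as $\psi_0\to Q_{m_0}$ in $H^1_\alpha$.
\end{corollary}

\begin{remark}
These results prove, for the present model, the analogues of the attractor conjecture and of the sharp mass bound conjectured in \cite{LL}. They do not cover the pure Coulomb potential $|x|^{-1}$, short-range potentials, or the focusing sign. We do not compute $\delta$. Nor do we give an asymptotic profile for the remainder in \eqref{res}; since $w$ is of long range, one does not expect it to be a free wave.
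\end{remark}

The difficulty is that a large solution is not close to any known profile. We first prove that a stationary measure has mass $M\lesssim|e_\alpha|/w(\ell)$. The proof follows \cite{LL} in playing the repulsion against a convex weight, but our weight grows exponentially across the potential barrier, in the spirit of \cite{FH}. By \eqref{ass}, the self-generated force is then weak at the scale $\ell$, although the potential is not small.

It would be natural to apply next a virial estimate to the difference between the solution and a standing wave, as in the Liouville theorems of Martel and Merle \cite{MM}. But there is no standing wave if $M>m_c$, and near $m_c$ the spectral gap closes. We use instead the profile obtained by linear regression of $u$ on its component along $G$, with respect to the measure. The error made by this profile has zero expectation in the virial identity. (Invariant measures enter the resolution problem in a different, statistical, way in \cite{Ch}.)

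To pass from measures to individual solutions, we use convex weights that depend on time, a device familiar from \cite{Gr,Na}. They show that the weak limit points of $\psi$ form a compact set of standing waves. A last virial estimate prevents the mass parameter from drifting.

Section \ref{s2} collects the basic tools. Theorem \ref{th1} is proved in Sections \ref{s3}--\ref{s5}, and Theorem \ref{th2} in Sections \ref{s6}--\ref{s7}.

As for notation, $\|\cdot\|$ is the $L^2$-norm, and $\langle\cdot,\cdot\rangle$ is anti-linear in the first entry. We write $r=|x|$, $\langle x\rangle=(1+r^2)^{1/2}$, $\|\sigma\|_*=\|\sigma\|_{L^1}+\|\sigma\|_{L^5}$, and $D^2a(\nabla v)=\sum\partial_{ij}a\,\partial_iv\,\overline{\partial_jv}$. For a function or solution $u$, we set $\rho=|u|^2$, $j=\im\,\overline u\nabla u$ and $V=w*\rho$. The letters $f,q$ denote the components of the element of $H^1_\alpha$ at hand. In Sections \ref{s2}--\ref{s5}, the constants in $\lesssim$ and $\approx$ are absolute unless indicated.

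\section{Convolution estimates and the virial identity for $-\Delta_\alpha$}\label{s2}

Replacing $\psi$ by $\ell\psi(\ell^2t,\ell x)$ and $w$ by $\ell^2w(\ell\,\cdot)$, we assume from now on that $\ell=1$. We set
\[
\kappa:=k(1)\,,\quad \chi:=G/\|G\|\,,\quad \|u\|_{H^1_\alpha}^2:=h[u]+2\|u\|^2,\quad h^\sharp[u]:=h[u]+\frac{|q|^2}{4\pi}\,.
\]
Recall that $\|G\|^2=1/4\pi$ and that $G=\frac1{2\pi}\log(r_0/r)+O(r^2|\log r|)$ near the origin, where $r_0=2e^{-\gamma}>1$.

\begin{lemma}\label{l:w}
\emph{(i)} The function $k$ is non-increasing, while $rk$ and $rw$ are non-decreasing. Moreover,
\begin{gather*}
k\le w\,,\qquad 0\le w''\le 2k/r^2,\qquad |w'|\le\kappa\,(r^{-1}+r^{-3/2})\,,\\
k(1/\delta)\ge\kappa/2\,,\qquad w(1)\ge\tfrac\kappa2\log\tfrac1\delta\,.
\end{gather*}
\emph{(ii)} $\mathsf D(\sigma)>0$ for every real $\sigma\ne0$ in $L^1\cap L^5$.

\noindent\emph{(iii)} One has $\|\nabla w*\sigma\|_{L^\infty}+\|(w-w(1))_+*\sigma\|_{L^\infty}\lesssim\kappa\|\sigma\|_*$, and
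\begin{equation}\label{far}
\Big|(\nabla w*\sigma)(x)-\nabla w(x)\int\sigma\Big|\lesssim\frac{k(r)}{r^2}\,\|\langle x\rangle^3\sigma\|_*\qquad\text{for } r\ge2\,.
\end{equation}
\end{lemma}

\begin{proof}
The claims on $k$ follow by integrating \eqref{ass}; in particular $k(r)\le\kappa r^{-1/2}$ for $r\le1$ and $k(1/\delta)\ge\delta^\delta\kappa$. The remaining claims in (i) follow from $w(r)=\int_r^\infty k(s)\,\ud s/s$, $(rw)'=w-k$ and $r^2w''=k-rk'$.

For (ii), write $w(r)=\int_0^\infty\log_+(s/r)\,|k'(s)|\,\ud s$. The Fourier transform of $\log_+(s/|x|)$ is a positive multiple of $(1-J_0(s|p|))/|p|^2>0$.

The first bound in (iii) is H\"older's inequality, since $r^{-3/2}\in L^{5/4}_{\rm loc}$. For \eqref{far}, use the mean value theorem for the part of $\sigma$ in $|y|\le r/2$. For the other part, use the first bound and $\kappa\le rk(r)$.
\end{proof}

We call a real function $a\in C^4(\R^2\setminus\{0\})$ an \emph{admissible weight} if its derivatives of orders $1$ to $4$ are bounded for $r\ge1$ and, for some $b_0\in\R$, the derivatives of $a-b_0r^2/2$ of order $n\in\{1,\dots,4\}$ are $O(r^{3-n})$ near the origin. We set
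\begin{gather*}
A_av:=\nabla a\cdot\nabla v+\tfrac12(\Delta a)v\,,\qquad P_a(v):=\im\langle v,A_av\rangle\,,\\
C_a[v]:=2b_0h^\sharp[v]+2\int(D^2a-b_0I)(\nabla v)-\frac12\int(\Delta^2a)|v|^2 .
\end{gather*}
The operator $A_a:H^1_\alpha\to L^2$ is bounded and anti-symmetric. For $a=r^2/2$, the next lemma is due to Finco and Noja \cite{FN}.

\begin{lemma}\label{l:vir}
Let $a$ be admissible, and let $v\in C(I;H^1_\alpha)$ solve $\ii\partial_tv=Hv+F$ with $F\in C(I;L^2)$. Then
\begin{equation}\label{vir}
\frac{\ud}{\ud t}P_a(v)=C_a[v]+2\re\langle F,A_av\rangle\,.
\end{equation}
Moreover, for $v\in H^2_\alpha$,
\begin{equation}\label{ren}
C_a[v]=\lim_{\varrho\downarrow0}\bigg\{\int_{r>\varrho}\Big(2D^2a(\nabla v)-\frac12(\Delta^2a)|v|^2\Big)-\frac{b_0|q|^2}{\pi}\Big(\log\frac{r_0}\varrho-\frac12\Big)\bigg\}.
\end{equation}
\end{lemma}

\begin{proof}
For $v\in H^2_\alpha$ one has $v=\frac q{2\pi}\log(r_0/r)+O(r^{1/2})$ and $\int_{r=\varrho}|\nabla f|^2=O(\varrho^{1/2})$. Green's formula on $r>\varrho$ therefore gives
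\[
h[v]=\lim_{\varrho\downarrow0}\Big\{\int_{r>\varrho}|\nabla v|^2-\frac{|q|^2}{2\pi}\log\frac{r_0}\varrho\Big\}\,,
\]
whence \eqref{ren}. The usual integration by parts in $2\re\int_{r>\varrho}(-\Delta\overline v)A_av$ yields the integral in \eqref{ren} and the boundary term
\[
b_0\int_{r=\varrho}\big(2\varrho|\partial_rv|^2-\varrho|\nabla v|^2+2\re\,v\,\partial_r\overline v\big)+o(1)=\frac{b_0|q|^2}{\pi}\Big(\frac12-\log\frac{r_0}\varrho\Big)+o(1)\,.
\]
Thus $2\re\langle Hv,A_av\rangle=C_a[v]$. This proves \eqref{vir} with $v$ and $F$ replaced by their images under $(1+\frac1n(H+2))^{-1}$. Let $n\to\infty$ in the integrated identity.
\end{proof}

For real $V$ one has $2\re\langle Vv,A_av\rangle=-\int\nabla a\cdot\nabla V\,|v|^2$. Hence solutions to \eqref{eq} satisfy $\frac{\ud}{\ud t}P_a(u)=C_a[u]+K_a(\rho)$, where
\begin{align*}
K_a(\sigma)&:=-\int\nabla a\cdot(\nabla w*\sigma)\,\sigma\\
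&\phantom{:}=\frac12\iint\big(\nabla a(x)-\nabla a(y)\big)\cdot(x-y)\,\frac{k(|x-y|)}{|x-y|^2}\,\sigma(x)\sigma(y)\,.
\end{align*}
The last integrand is non-negative if $a$ is convex and $\sigma\ge0$.

\begin{lemma}\label{l:pair}
Let $\nabla a=b(r)x$ with $b\ge0$ non-decreasing, and let $R_0>0$. If $g$ is non-decreasing and $0\le g(r)\le b(r)k(R_0+r)$, then for all $\sigma\ge0$
\[
K_a(\sigma)\ge\frac18\Big(\int\sigma\Big)\int g\,\sigma\,.
\]
\end{lemma}

\begin{proof}
With $b_x=b(|x|)$,
\[
2(b_xx-b_yy)\cdot(x-y)=(b_x+b_y)|x-y|^2+(b_x-b_y)(|x|^2-|y|^2)\,,
\]
and the last term is non-negative. If $s=\max\{|x|,|y|\}$, then $k(|x-y|)\ge k(2s)\ge\frac12k(R_0+s)$. So $(b_x+b_y)k(|x-y|)\ge\frac12g(s)\ge\frac12g(|x|)$.
\end{proof}

\section{Ionisation bound for stationary measures}\label{s3}

In this Section and the next, $\E$ is the expectation with respect to a stationary measure of mass $M$. Invariance and Lemma \ref{l:vir} give, for every admissible weight,
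\begin{equation}\label{avg}
\E\big(C_a[u]+K_a(\rho)\big)=0\,.
\end{equation}

\begin{lemma}\label{l:mom}
For all integers $n\ge2$ one has $\E\|\langle x\rangle^nu\|_{H^1_\alpha}^2<\infty$ and, for every $R_0>0$,
\begin{equation}\label{mom}
M\,\E\int r^nk(R_0+r)\,\rho\;\lesssim_n\;\E\int r^{n-2}\rho\,.
\end{equation}
Identity \eqref{avg} remains true for weights whose derivatives grow polynomially.
\end{lemma}

\begin{proof}
Let $a=r^{n+2}/(n+2)$. Define convex admissible weights $a_R$, equal to $a$ for $r\le R$, by cutting off $a''$ smoothly between $R$ and $2R$. Then $|\Delta^2a_R|\lesssim_nr^{n-2}$. By \eqref{avg} and Fatou's lemma,
\[
\E\int r^n|\nabla u|^2+\E K_a(\rho)\lesssim_n\E\int r^{n-2}\rho\,.
\]
Lemma \ref{l:pair} gives \eqref{mom}. Since $k(1+r)\ge\kappa/(1+r)$, all moments are finite by induction on $n$. The last claim follows by truncating the weight and using dominated convergence.
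\end{proof}

\begin{proposition}\label{p:ion}
Every stationary measure satisfies $M\,w(1)\lesssim1$.
\end{proposition}

\begin{proof}
Let $\Lambda:=(cMw(1))^{1/2}$, with an absolute constant $c>0$ chosen below. Assuming that $\Lambda$ exceeds a large absolute constant, we construct a weight that contradicts \eqref{avg}.

Given a positive function $\nu$ on $[0,\infty)$, put $\Phi(r)=\int_0^r\nu$, and define $a$ by
\begin{equation*}\tag{a}
a'(r)=r\,b(r)\,,\qquad b(r):=2\int_0^1e^{2\Phi(r)-2\Phi(sr)}s\,\ud s\,.
\end{equation*}
Then $b(0)=1$ and $\Delta a=2+2\nu a'$. Differentiating this equation, we find
\[
-\tfrac12\Delta^2a=-\tfrac1r(r\nu'a'+r\nu a'')',\qquad a'''+\frac{a''}r=\frac{a'}{r^2}+2(\nu a')'.
\]
These two relations combine to give
\begin{equation*}\tag{b}
-\frac12\Delta^2a+\frac2r(ra''\nu)'-2a''\nu^2=a'U\,,\qquad U:=(\nu^2)'-\nu''-\frac{\nu'}r+\frac\nu{r^2}\,.
\end{equation*}

\emph{Choice of $\nu$.} Let $\vartheta$ be smooth and non-decreasing, with $\vartheta=0$ on $[0,1]$ and $\vartheta=1$ on $[2,\infty)$. For large $R_1$ and $\tau:=\frac12w(1+2R_1)$, take
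\[
\nu(r):=\sqrt{cM\,w(1+r)}\;\vartheta\big(w(1+r)/\tau\big)+\frac2r\,\vartheta(r/R_1)\,.
\]
For $r\le R_1$ we have $\nu=\sqrt{cMw(1+r)}$. There, Lemma \ref{l:w}(i) gives $\nu'\le0$, $\nu''\le\nu/(1+r)^2$ and $\nu\ge\Lambda/\sqrt{1+r}$. Hence
\[
U\ge-cM|w'(1+r)|+\nu\big(r^{-2}-(1+r)^{-2}\big)\,.
\]
For $r\ge R_1$, the quantity $\nu+r|\nu'|+r^2|\nu''|$ tends to zero uniformly as $R_1\to\infty$. So there $U\ge-CcM|w'(1+r)|-o(1)r^{-2}$, with $C$ depending only on $\vartheta$. The last term is negligible, because $|w'(1+r)|\ge\kappa(1+r)^{-2}$. Fixing $c$ small and then $R_1$ large, we obtain
\begin{equation*}\tag{c}
a'U\ge-\frac M{16}\,b\,k(1+r)+\frac{\Lambda}{2r}\,\mathbf 1_{r\le1}\,.
\end{equation*}
Here we used $b\ge1$. For large $r$ we have $\nu=2/r$, so $a$ is a polynomial there.

\emph{The interaction term.} For $r\ge1$ we have $r\nu\ge2$, so $rb'=2+2(r\nu-1)b\ge b$. For $r\le1$, differentiate (a). The mean of $s$ with respect to $e^{-2\Phi(sr)}s\,\ud s$ is at most $2/3$, so
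\[
b'/b\ge2\nu(r)-\tfrac43\Lambda\ge\big(\sqrt2-\tfrac43\big)\Lambda\ge1\,.
\]
Thus $b/(1+r)$ is increasing. Consequently $a$ is convex and $b\,k(1+r)$ is increasing, and Lemma \ref{l:pair} yields
\begin{equation*}\tag{d}
K_a(\rho)\ge\frac M8\int b\,k(1+r)\,\rho\,.
\end{equation*}

\emph{The point interaction.} Let
\[
\nu_*:=\frac{1-\vartheta(2\Lambda r)}{r\,\big(\log(r_0/r)+\frac12\big)}\,,\qquad \widetilde\nu:=\nu+\nu_*\,.
\]
Thus $\nu_*$ is supported in $r\le1/\Lambda$, and $\nu_*'+\nu_*/r-\nu_*^2=0$ for $r\le1/2\Lambda$. For compactly supported $u\in H^2_\alpha$, insert in \eqref{ren} the bound
\[
2D^2a(\nabla u)\ge2a''|\partial_ru|^2\ge-\frac1r\partial_r\big(2ra''\widetilde\nu\rho\big)+\Big(\frac2r(ra''\widetilde\nu)'-2a''\widetilde\nu^{\,2}\Big)\rho\,,
\]
which expresses $a''|\partial_ru+\widetilde\nu u|^2\ge0$. The divergence term contributes
\[
2a''(\varrho)\,\widetilde\nu(\varrho)\int_{r=\varrho}\rho=\frac{|q|^2}\pi\Big(\log\frac{r_0}\varrho-\frac12\Big)+o(1)\,,
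\]
and this cancels the last term in \eqref{ren}. By (b),
\[
C_a[u]\ge\int\Big(a'U+2a''\big(\nu_*'+\nu_*/r-\nu_*^2\big)+2(a'''-2a''\nu)\nu_*\Big)\rho\,.
\]
On $r\le1/\Lambda$, formula (a) gives $a''\lesssim1$ and $|a'''|\lesssim\Lambda$. So the terms containing $\nu_*$ are $O(\Lambda/(r\log\Lambda))$, and for large $\Lambda$ they are absorbed by the last term in (c). By density, the resulting bound holds whenever $\langle x\rangle^nu\in H^1_\alpha$ for all $n$. With (d), we get almost surely
\[
C_a[u]+K_a(\rho)\ge\frac M{16}\int b\,k(1+r)\rho>0\,,
\]
which contradicts \eqref{avg}.
\end{proof}

\section{Rigidity of stationary measures}\label{s4}

Replacing $u$ by $u/\sqrt M$ and $w$ by $Mw$, we normalise $M=1$. By Proposition \ref{p:ion} and Lemma \ref{l:w}, we now have $w(1)\lesssim1$ and $\kappa\lesssim1/\log(1/\delta)$. We take $\delta$ so small that $\kappa\le1$, and set
\[
\lambda(x):=1+\kappa r\,,\qquad \varepsilon:=\frac{\kappa^2}{k(1/\kappa)}\,,\qquad\beta:=\kappa\,\varepsilon^{-1/8}.
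\]
From $k(1/\delta)\ge\kappa/2$ and the monotonicity of $k$ and $rk$,
\begin{equation}\label{eps}
\kappa\le\varepsilon\le2\max\{\kappa,\delta\}\,,\qquad\frac{\kappa^2}{\varepsilon\lambda}\le k(\lambda/\kappa)\le\frac{\kappa^2}\varepsilon\,.
\end{equation}
Thus $\varepsilon$ is as small as we please if $\delta$ is small. We begin with some uniform bounds.

\begin{lemma}\label{l:unif}
One has $\|u\|_{H^1_\alpha}\lesssim1$ almost surely, and $\E\|\lambda^5u\|^2\lesssim1$. Moreover, for all $\sigma\in L^1\cap L^5$,
\begin{equation}\label{osc}
|(w*\sigma)(x)-(w*\sigma)(0)|\lesssim\beta\,\lambda(x)\,\|\sigma\|_*\,.
\end{equation}
\end{lemma}

\begin{proof}
Identity \eqref{avg} with $a=r^2/2$ gives $\E h[u]\le0$. Since $\mathsf D(\rho)\le w(1)+C\kappa\|u\|^2_{H^1_\alpha}$, the mean energy is at most an absolute constant $E_0$. This applies also to the measure conditioned on the invariant set $\{E>E_0\}$, so that set must be null. Hence $h[u]\le E_0$ almost surely.

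By \eqref{mom} with $R_0=1/\kappa$ and \eqref{eps}, $\E\int(\kappa r)^n\lambda^{-1}\rho\lesssim_n\E\int(\kappa r)^{n-2}\rho$. The second claim follows by induction.

In \eqref{osc}, the part $(w-w(1))_+$ of $w$ is covered by Lemma \ref{l:w}(iii). As $w$ is convex in $r$, the function $\min\{w,w(1)\}$ changes by at most $w(1)-w(1+r)$ under a translation of length $r$. For $1\le s\le1+r$ we have $k(s)\le\kappa$ and $sk(s)\le(\lambda/\kappa)k(\lambda/\kappa)\le\lambda\kappa/\varepsilon$. Therefore
\[
w(1)-w(1+r)\le\int_1^\infty\kappa\Big(\frac\lambda{\varepsilon s}\Big)^{1/8}\frac{\ud s}s\le8\beta\lambda\,.\qedhere
\]
\end{proof}

For $\xi=f+qG$ orthogonal to $\chi$, define
\[
X^2:=\|\nabla f\|^2+|q|^2,\qquad Y^2:=\int\lambda^2k(\lambda/\kappa)|\xi|^2,\qquad N^2:=X^2+Y^2 .
\]
Orthogonality gives $\langle G,f\rangle=-q/4\pi$ and $\|f\|^2=\|\xi\|^2+|q|^2/4\pi$. Hence
\begin{equation}\label{hs}
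h^\sharp[\xi]=\|\nabla f\|^2+\frac{|q|^2}{2\pi}\,.
\end{equation}
We shall use the inequalities
\begin{gather}
\kappa^2\int\lambda|\xi|^2\le\varepsilon Y^2,\qquad\kappa\|\xi\|_{H^1_\alpha}\lesssim\varepsilon^{1/2}N\,,\label{i1}\\
\kappa\,\sup_y\int\big(|x-y|^{-1}+|x-y|^{-3/2}\big)|\xi(x)|^2\,\ud x\lesssim\varepsilon^{1/2}N^2,\label{i2}\\
\int(1+r)^3\chi\,\big(r|\nabla\xi|+|\xi|\big)\lesssim X\,.\label{i3}
\end{gather}
Here \eqref{i1} follows from \eqref{eps}. For \eqref{i2}, the inequality $\int|x-y|^{-s}|f|^2\lesssim_s\|\nabla f\|^s\|f\|^{2-s}$, $0<s<2$, bounds the integral by $C(X\|\xi\|+X^2)$, and \eqref{i1} applies. Finally, \eqref{i3} follows from Poincar\'e's inequality on balls, the exponential decay of $\chi$, and $|\langle G,f\rangle|\lesssim X$.

In the rest of this Section we use the weight
\begin{equation}\label{a}
a:=\frac{r^2}2+\frac{\kappa^2r^4}4\,,\qquad\nabla a=b\,x\,,\qquad\frac{\lambda^2}2\le b=1+\kappa^2r^2\le\lambda^2,
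\end{equation}
and we write $A=A_a$. Given a profile $\phi\in H^2_\alpha$ with $\langle\chi,\phi\rangle=1$, we decompose
\[
u=z\phi+\xi\,,\qquad z:=\langle\chi,u\rangle\,,\qquad \xi\perp\chi\,.
\]
Let $V_*:=w*|\phi|^2/\|\phi\|^2$ and $W:=V-V_*$. If $u$ solves \eqref{eq}, then $\ii\dot z=-z+\langle\chi,Vu\rangle$, and therefore
\begin{equation}\label{xi}
\ii\partial_t\xi=H\xi+V\xi+T\phi+zS\,,
\end{equation}
where
\begin{equation}\label{TS}
T:=z\big(W-\langle\chi,W\phi\rangle\big)-\langle\chi,V\xi\rangle\,,\qquad S:=\big(H+1+V_*-\langle\chi,V_*\phi\rangle\big)\phi\,.
\end{equation}
The function $S$ depends only on $\phi$. The next lemma shows that the other terms in \eqref{xi} make a positive contribution to the virial identity. No smallness of $\xi$ is assumed.

\begin{lemma}\label{l:coer}
Let $C_1\ge1$. Suppose that $\|u\|=1$, that $\|u\|_{H^1_\alpha}$ and $\|\phi\|_{H^1_\alpha}$ are at most $C_1$, that $\|\lambda^4(\phi-\chi)\|\le C_1\beta$, and that $\langle x\rangle^n\xi\in H^1_\alpha$ for all $n$. If $\varepsilon$ is small enough in terms of $C_1$, then
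\[
\mathcal D:=C_a[\xi]-\int\nabla a\cdot\nabla V\,|\xi|^2+2\re\langle T\phi,A\xi\rangle\;\ge\;\frac{N^2}{40}\,.
\]
\end{lemma}

\begin{proof}
Constants in this proof may depend on $C_1$. Put $\zeta=\phi-\chi$. Since $D^2a\ge I$ and $\Delta^2a=16\kappa^2$, \eqref{hs} and \eqref{i1} give
\begin{equation*}\tag{a}
C_a[\xi]\ge X^2/\pi-8\varepsilon Y^2 .
\end{equation*}

For the second term of $\mathcal D$, split $\rho=|\xi|^2+\sigma_0+\sigma_1$ with
\[
\sigma_0:=|z\chi+\xi|^2-|\xi|^2,\qquad\sigma_1:=|u|^2-|u-z\zeta|^2 .
\]
Then $\int\sigma_0=|z|^2$, $\|\langle x\rangle^3\sigma_0\|_*\lesssim1$ and $\|\lambda^3\sigma_1\|_{L^1}\lesssim\beta\le\varepsilon^{7/8}$. In particular $|z|^2+\|\xi\|^2\ge\frac12$.

By Lemma \ref{l:pair} with $R_0=1/\kappa$, the density $|\xi|^2$ contributes at least $\frac1{16}\|\xi\|^2Y^2$.

For $\sigma_0$, Lemma \ref{l:w}(iii) gives
\[
-x\cdot(\nabla w*\sigma_0)\ge|z|^2k(\lambda/\kappa)-C\kappa/(1+r)\,.
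\]
Since $\kappa\lambda^2/(1+r)\le\kappa/r+2\kappa^2\lambda$, inequalities \eqref{i1} and \eqref{i2} show that $\sigma_0$ contributes at least $\frac12|z|^2Y^2-C\varepsilon^{1/2}N^2$.

The contribution of $\sigma_1$ is bounded in modulus by
\[
\iint|\nabla a(x)|\,|\nabla w(x-y)|\,|\xi(x)|^2\,|\sigma_1(y)|\,.
\]
Where $|x|\ge2|y|+2$, we have $|\nabla a(x)||\nabla w(x-y)|\lesssim\lambda^2k(r)\lesssim\kappa+\lambda^2k(\lambda/\kappa)$. This region gives at most $C\beta(\kappa\|\xi\|^2+Y^2)\lesssim\varepsilon^{7/8}Y^2$. Where $|x|\le2|y|+2$, we have $|\nabla a(x)|\lesssim\lambda(y)^3/\kappa$. By \eqref{i2}, this region gives at most $C(\beta/\kappa)\varepsilon^{1/2}N^2=C\varepsilon^{3/8}N^2$. Altogether,
\begin{equation*}\tag{b}
-\int\nabla a\cdot\nabla V\,|\xi|^2\ge\frac{Y^2}{32}-C\varepsilon^{3/8}N^2 .
\end{equation*}

It remains to estimate the last term of $\mathcal D$. We have
\[
\rho-\frac{|\phi|^2}{\|\phi\|^2}=\big(|z|^2-\|\phi\|^{-2}\big)|\phi|^2+2\re\,\overline{z\phi}\,\xi+|\xi|^2 .
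\]
The left-hand side has zero integral, so $\big||z|^2-\|\phi\|^{-2}\big|\lesssim\|\xi\|$. Hence its $\|\cdot\|_*$-norm is $O(\|\xi\|_{H^1_\alpha})$. The function $T$ does not change if constants are added to $V$ or $W$. Thus \eqref{osc} and \eqref{i1} yield
\[
|T|\lesssim\beta\lambda\|\xi\|_{H^1_\alpha}\lesssim\varepsilon^{3/8}\lambda N\,.
\]
Next, $|A\xi|\lesssim\lambda^2(r|\nabla\xi|+|\xi|)$. By \eqref{i3} and \eqref{i1},
\[
\int\lambda|\phi||A\xi|\lesssim X+\|\lambda^4\zeta\|\,\big(\|\lambda^{-1}r\nabla\xi\|+\|\xi\|\big)\lesssim X+\frac\beta\kappa N\lesssim\varepsilon^{-1/8}N\,.
\]
So $|\langle T\phi,A\xi\rangle|\lesssim\varepsilon^{1/4}N^2$. Together with (a) and (b), this proves the lemma.
\end{proof}

We can now prove the rigidity, by applying the lemma twice.

\begin{proposition}\label{p:rig}
If $\delta$ is small enough, every stationary measure is carried by a circle $\{e^{\ii\theta}Q\}$, where $Q$ is a real radial solution to \eqref{sw} with $\langle\chi,Q\rangle>0$. In the normalisation $M=1$, the profile $\phi=Q/\langle\chi,Q\rangle$ satisfies the hypotheses of Lemma \ref{l:coer} with an absolute constant $C_1$.
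\end{proposition}

\begin{proof}
Rotations and complex conjugation map stationary measures to stationary measures. Averaging over these symmetries, we may assume that the measure is invariant under them. Indeed, they preserve any circle of the stated form, and if the averaged measure is carried by such a circle, then so is the original one.

Let $\phi\in H^2_\alpha$ be a fixed profile with $\langle\chi,\phi\rangle=1$ and $\langle x\rangle^n\phi\in H^1_\alpha$ for all $n$. Apply Lemma \ref{l:vir} to \eqref{xi} with truncations of the weight \eqref{a}, take expectations, and remove the truncation by Lemma \ref{l:mom}. This gives
\begin{equation*}\tag{a}
\E\,\mathcal D=-2\re\,\big\langle S,A\,\E(\overline z\,\xi)\big\rangle\,.
\end{equation*}

\emph{First choice: $\phi=\chi$.} Then $|S|\lesssim\beta\lambda\chi$ by \eqref{osc}. So Lemma \ref{l:coer}, (a) and \eqref{i3} give $\E N^2\lesssim\beta\,\E N$, whence $\E N^2\lesssim\beta^2$. By \eqref{i1}, $\E\|\xi\|^2\lesssim\varepsilon^{3/4}$. Therefore $\E|z|^2\ge\frac12$.

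\emph{Second choice:}
\[
\phi:=\frac{\E(\overline z\,u)}{\E|z|^2}\,.
\]
This function is real and radial, with $\langle\chi,\phi\rangle=1$ and $\|\phi\|_{H^1_\alpha}\lesssim1$. All its weighted $H^1_\alpha$-norms are finite by Lemma \ref{l:mom}. The time derivative of $\overline zu$ has zero expectation, and this reads
\begin{equation*}\tag{b}
(H+1)\phi=g:=-\frac1{\E|z|^2}\,\E\big(\overline z\,Vu-\overline{\langle\chi,Vu\rangle}\,u\big)\,.
\end{equation*}
In particular $\phi\in H^2_\alpha$. In $g$ we may replace $V$ by $V-V(0)$, so Lemma \ref{l:unif} gives $\|\lambda^4g\|\lesssim\beta$. Write $\phi-\chi=f+qG$. Then $(1-\Delta)f=g$, that is, $f=G*g$, and so $\|\lambda^4f\|\lesssim\beta$. Also $q=-4\pi\langle G,f\rangle$, because $\phi-\chi\perp\chi$. Hence $\|\lambda^4(\phi-\chi)\|\lesssim\beta$, and Lemma \ref{l:coer} applies with an absolute $C_1$.

By the choice of $\phi$, we now have $\E(\overline z\xi)=0$. So (a) gives $\E N^2=0$, that is, $u=z\phi$ almost surely. Since $\|u\|=1$, the measure is carried by the circle through $Q=\phi/\|\phi\|$, and (b) reduces to \eqref{sw}.
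\end{proof}

The constant $\delta$ is fixed from now on.

\section{Structure of the standing waves}\label{s5}

We drop the normalisation of the mass. The uniqueness argument below is the classical one for functionals convex in the density \cite{BBL}; see \cite{FOR} for local non-linearities with a point interaction.

\begin{lemma}\label{l:sw}
Let $Q\ne0$ solve \eqref{sw}. Then $0\le\omega<1$, and $Q$ is positive and radial up to a phase. Up to a phase, it is the only minimiser of $E+\omega\|\cdot\|^2$ on $H^1_\alpha$.
\end{lemma}

\begin{proof}
The uniform measure on $\{e^{\ii\theta}Q\}$ is stationary. By Proposition \ref{p:rig}, we may take $Q$ real and radial with $\langle\chi,Q\rangle>0$. Let $V=w*Q^2$. By Lemma \ref{l:mom} and \eqref{far}, $V'\in L^1(1,\infty)$ and $V\to0$ at infinity.

The function $y=r^{1/2}Q$ solves $y''=(\omega+U)y$ with $U=V-1/4r^2$. If $\omega<0$, the logarithmic derivative of $y'^2-(\omega+U)y^2$ is $O(|U'|)$ for large $r$. This quantity would then have a positive limit, which is incompatible with $y,y'\in L^2(1,\infty)$. So $\omega\ge0$. Also $\omega<1$, since $H\ge-1$ and $V>0$.

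If $Q(r_1)=0$, multiplying \eqref{sw} by $Q$ and integrating over $r>r_1$ gives $Q=0$ there, and hence everywhere. So $Q>0$.

Since $V\ge0$, the operator $H+V$ has at most one negative eigenvalue, counted with multiplicity. The corresponding eigenfunction can be taken real and radial, and it is positive by the same argument. It is therefore not orthogonal to $Q$, and we conclude that $H+V+\omega\ge0$. Now for all $u\in H^1_\alpha$,
\[
E(u)+\omega\|u\|^2-E(Q)-\omega\|Q\|^2=h[u]+\int(V+\omega)|u|^2+\tfrac12\mathsf D(|u|^2-Q^2)\ge0\,.
\]
Equality forces $|u|=Q$, and then $u$ solves \eqref{sw}. By the first part of the proof, $u=e^{\ii\theta}Q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]
By Lemma \ref{l:sw}, there is at most one positive solution for each frequency, and at most one for each mass. Constants in this paragraph may depend on $w$. With $z=\langle\chi,u\rangle$ we have $h[u]\ge-|z|^2$, and $h[u]+|z|^2$ is a non-negative form. So $E$ is weakly lower semi-continuous. Since $w(x-y)\gtrsim e^{-|x|-|y|}$, we also have $\mathsf D(|u|^2)\gtrsim|z|^4$. For $0<\omega<1$, the functional $E+\omega\|\cdot\|^2$ is therefore coercive, and it is negative on small multiples of $\chi$. Its minimiser gives a positive solution $Q^{(\omega)}$. Testing \eqref{sw} against $Q^{(\omega)}$ gives $\omega\|Q^{(\omega)}\|^2\le|z|^2\lesssim1-\omega$.

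On real functions, the linearisation of \eqref{sw} at $Q=Q^{(\omega)}$ is
\[
L=H+\omega+w*Q^2+2Q\,w*(Q\,\cdot\,)\,.
\]
It is strictly positive by Lemmas \ref{l:w}(ii) and \ref{l:sw}, and its essential spectrum is $[\omega,\infty)$. So $L$ is invertible. By the implicit function theorem and uniqueness, $\omega\mapsto Q^{(\omega)}\in H^2_\alpha$ is $C^1$, and
\[
\partial_\omega\|Q^{(\omega)}\|^2=-2\langle Q,L^{-1}Q\rangle<0\,.
\]
Thus the mass increases from $0$ to a limit $m_c$ as $\omega$ decreases from $1$ to $0$. Proposition \ref{p:ion} gives $m_c\lesssim1/w(1)$.

As $\omega\downarrow0$, the functions $Q^{(\omega)}$ are bounded in $H^1_\alpha$, and they are tight in $L^2$ by \eqref{mom} with $n=2$. They converge in $L^2$ to a solution $Q_{m_c}$ with $\omega=0$ and mass $m_c$. Since $H+w*Q_{m_c}^2\ge0$, testing with $\chi$ gives $1\le m_c\|w*\chi^2\|_{L^\infty}\lesssim m_cw(1)$. This proves (i), and (ii) follows from Proposition \ref{p:rig}.
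\end{proof}

For later use, we note that $m\mapsto Q_m$ is $C^1$ on $(0,m_c)$. Moreover, $Q_m$, $\partial_mQ_m$ and their gradients decay exponentially, locally uniformly in $m$. This follows from the maximum principle for their radial equations, because $\omega_m>0$ and $w*Q_m^2\ge0$.

\section{Attraction to the standing waves in the energy space}\label{s6}

From here on, constants may depend on $w$ and on the solution under consideration. We first control the mass that lies far from the origin.

Fix a smooth convex function $\ff$ with $\ff=0$ on $(-\infty,1]$, $\ff''>0$ on $(1,10)$, and $\ff'=1$ on $[10,\infty)$. Let $u$ solve \eqref{eq}. For $e\in\mathbb S^1$, $v\ge0$ and $R\ge1$, put $s:=(e\cdot x-vt)/R$ and
\begin{align*}
\mathcal M_R(t)&:=\int\ff'(s)\,(2e\cdot j-v\rho)\,,\\
\mathcal I_R(t)&:=\frac1R\int\ff''(s)\,|(2\ii e\cdot\nabla+v)u|^2+2K_{R\ff(s)}(\rho)\;\ge\;0\,.
\end{align*}
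We always have $vt\ge0$ below. Thus the weight $R\ff(s)$ vanishes for $r\le R$ and does not see the point interaction. Let $\mathfrak t(R):=\sup_t\int_{r\ge R}\rho$.

\begin{lemma}\label{l:mono}
Let $R(t)\ge R_*\ge1$ be smooth and concave on $[t_1,t_2]$. Then
\[
\mathcal M_{R(t_2)}(t_2)-\mathcal M_{R(t_1)}(t_1)\ge-C\,\mathfrak t(R_*)\Big(|\dot R(t_1)|+|\dot R(t_2)|+\int_{t_1}^{t_2}R^{-3}\,\ud t\Big)\,,
\]
where $C$ depends only on $\ff$. If $R$ is constant, one may add $\int_{t_1}^{t_2}\mathcal I_R\,\ud t$ to the right-hand side.
\end{lemma}

\begin{proof}
Let $a=R\ff(s)$ and $g(s)=s\ff'(s)-\ff(s)$. The function $g$ is bounded, non-negative, and supported in $s\ge1$. We have
\begin{equation}\label{dh}
\int(\partial_ta\,\rho+2\nabla a\cdot j)=\mathcal M_R-\dot R\int g(s)\rho\,.
\end{equation}
By Lemma \ref{l:vir} and $\partial_t\rho=-2\operatorname{div}j$, the time derivative of the left-hand side is
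\[
\frac1R\int\ff''(s)\,|(2\ii e\cdot\nabla+v+s\dot R)u|^2-\ddot R\int g(s)\rho-\frac1{R^3}\int\ff^{(4)}(s)\rho+2K_a(\rho)\,.
\]
All terms but the third are non-negative. Integrate in time.
\end{proof}

\begin{lemma}\label{l:Psi}
For the solution $\psi$, there is a function $\Psi(e,v)$ such that, for $R\ge1$,
\begin{equation}\label{win}
|\mathcal M_R(t_0)-\Psi(e,v)|+\int_{|t-t_0|\le R^2}\mathcal I_R\,\ud t\le\frac CR+o(1)\qquad\text{as }t_0\to\infty\,.
\end{equation}
The constant $C$ is independent of $R,e,v$. For fixed $R$, the term $o(1)$ is uniform for $e\in\mathbb S^1$ and bounded $v$.
\end{lemma}

\begin{proof}
Lemma \ref{l:mono} with $R(t)=\sqrt t$ gives
\begin{equation*}\tag{a}
\mathcal M_{\sqrt{t_2}}(t_2)\ge\mathcal M_{\sqrt{t_1}}(t_1)-Ct_1^{-1/2},\qquad1\le t_1\le t_2\,.
\end{equation*}
So the bounded function $\mathcal M_{\sqrt t}(t)$ has a limit $\Psi(e,v)$.

We claim that $\Psi$ is continuous. The equation $\partial_t\rho=-2\operatorname{div}j$, tested with a cut-off at scale $Lt_*$, gives for $L\ge1$
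\begin{equation}\label{cone}
\limsup_{t_*\to\infty}\;\sup_{0\le t\le t_*}\|\psi(t)\|_{L^2(r\ge Lt_*)}\lesssim1/L\,.
\end{equation}
Now $\Psi$ is the limit of the mean of \eqref{dh} over $[1,t_*]$, with $a=\sqrt t\,\ff(s)\le r$. Split $a=a\vartheta+a(1-\vartheta)$, where $\vartheta$ is a time-independent cut-off equal to $1$ for $r\le Lt_*$ and to $0$ for $r\ge2Lt_*$. By \eqref{cone}, the second part contributes $O((1+v)/L)$. The first part contributes $t_*^{-1}\int a\vartheta\rho$, evaluated between $t=1$ and $t=t_*$. The term at $t=1$ tends to zero by dominated convergence, and the term at $t=t_*$ is $CL$-Lipschitz in $(e,v)$. This proves the claim. By (a) and Dini's argument, $\mathcal M_{\sqrt t}(t)\to\Psi$ locally uniformly in $(e,v)$.

Apply Lemma \ref{l:mono} with $R(t)=\sqrt{t_0-t}$ on $[t_0/2,t_0-R^2]$, and with $R(t)=\sqrt{t-t_0}$ on $[t_0+R^2,\infty)$. Since $\mathcal M_{\sqrt{t-t_0}}(t)$ also tends to $\Psi$, we obtain
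\[
\mathcal M_R(t_0-R^2)\ge\Psi-C/R-o(1)\,,\qquad\mathcal M_R(t_0+R^2)\le\Psi+C/R\,.
\]
Lemma \ref{l:mono} with constant $R$, on $[t_0-R^2,t_0]$ and on $[t_0,t_0+R^2]$, now gives \eqref{win}.
\end{proof}

\begin{proposition}\label{p:esc}
For all $R\ge1$,
\[
\limsup_{t\to\infty}\;\sup_{|x_0|\ge8R}\;\int_{|x-x_0|\le R}|\psi(t)|^2\lesssim R^{-1/3}.
\]
\end{proposition}

\begin{proof}
By \eqref{cone}, it suffices to consider at time $t_0$ the points $|x_0|\le Lt_0$, provided the constant we get does not depend on $L$. Choose orthonormal vectors $e_1,e_2$ with $e_i\cdot x_0=|x_0|/\sqrt2$. Choose $v\in[0,L]$ so that $s_i:=(e_i\cdot x-vt)/R$ equals $5$ at $(t_0,x_0)$. Define
\begin{gather*}
B(t):=\{2\le s_1,s_2\le9\}\,,\qquad n(t):=\int_{B(t)}\rho\,,\\
d(t):=\int_{B(t)}\big|\big(2\ii\nabla+v(e_1+e_2)\big)\psi\big|^2 .
\end{gather*}
For $x,y\in B(t)$ we have
\[
\sum_{i=1,2}\big(\ff'(s_i(x))-\ff'(s_i(y))\big)\,e_i\cdot(x-y)\gtrsim\frac{|x-y|^2}R\,,\qquad k(|x-y|)\gtrsim\frac1R\,.
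\]
So the sum of the two functions $\mathcal I_R$ controls $d/R+n^2/R^2$, and \eqref{win} gives
\begin{equation*}\tag{a}
\int_{|t-t_0|\le R^2}\big(d+n^2/R\big)\,\ud t\lesssim1+o(1)\,.
\end{equation*}
Let $\vartheta(s_1,s_2)$ be a cut-off supported in $[2,9]^2$ and equal to $1$ on $[4,6]^2$. The continuity equation gives $|\frac{\ud}{\ud t}\|\vartheta\psi\||\lesssim d^{1/2}/R$. Hence, for $\tau\le R^2$,
\begin{equation}\label{trace}
\int_{|x-x_0|\le R}\rho(t_0)\lesssim\min_{|t-t_0|\le\tau}n(t)+\frac\tau{R^2}\int_{|t-t_0|\le\tau}d\,\ud t\,.
\end{equation}
By (a), the right-hand side is $O((R/\tau)^{1/2}+\tau/R^2)$ for large $t_0$. Take $\tau=R^{5/3}$.
\end{proof}

Let $\Omega$ be the set of weak $H^1_\alpha$-limit points of $\psi(t)$ as $t\to\infty$. The flow is weakly continuous on bounded sets. Indeed, by the Arzel\`a--Ascoli theorem, local compactness and the decay of $w$, a bounded sequence of solutions has a subsequence converging to a weak solution, and weak solutions are unique \cite[Section 5]{GMS}. Hence $\Omega$ is weakly compact and invariant in both time directions.

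Summing Proposition \ref{p:esc} over dyadic annuli gives $\int_{r\ge R}|u|^2\lesssim R^{-1/3}$ for all $u\in\Omega$. So $\Omega$ is compact in $L^2$, and on $\Omega$ the weak topology coincides with the $L^2$ topology.

\begin{proposition}\label{p:att}
Every element of $\Omega$ has the form $e^{\ii\theta}Q_m$ with $m\in[0,m_c]$.
\end{proposition}

\begin{proof}
Let $u$ be a solution in $\Omega$ with mass $M>0$. We first show that its variance is bounded. We know that $\mathfrak t(R)\to0$. Take $v=0$ and any $t_0\in\R$. Apply Lemma \ref{l:mono} on the three intervals where $R(t)=\max\{R,|t-t_0|^{1/2}\}$ is smooth. Since $\mathcal M_{R(t)}(t)\to0$ as $t\to\pm\infty$, we get
\[
\int_{|t-t_0|\le R^2}\mathcal I_R\,\ud t\lesssim\mathfrak t(R)/R\,.
\]
Use the notation of the previous proof with $|x_0|=5\sqrt2R$. For large $R$, at least half of the mass lies in $|y|\le R$ at all times. The pairs $x\in B$, $|y|\le R$ then contribute at least $cn/R^2$ to $\mathcal I_R$. So
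\[
\int_{|t-t_0|\le R^2}(d+n/R)\,\ud t\lesssim\mathfrak t(R)\,,
\]
and \eqref{trace} with $\tau=R^{3/2}$ bounds the mass in $|x-x_0|\le R$ by $CR^{-1/2}\mathfrak t(R)$. A fixed number of these balls covers the annulus $7R\le r\le8R$. Summing over annuli, we find
\[
\mathfrak t(7R)\lesssim R^{-1/2}\,\mathfrak t(R)\,.
\]
By iteration, $\mathfrak t$ decays faster than any power. Thus $\sup_t\|ru(t)\|<\infty$.

By truncation, the virial identity holds for $u$ with $a=r^2/2$, and $P_a(u(t))$ is bounded. The identity reads
\[
\frac{\ud}{\ud t}P_a(u)=2E(u)-\mathcal F(u)\,,\qquad\mathcal F(u):=\mathsf D(\rho)-\frac{|q|^2}{2\pi}-\frac12\int(k*\rho)\rho\,.
\]
The functional $\mathcal F$ is continuous on $\Omega$. Along a subsequence, the time averages of the Dirac masses at $u(t)$ converge to a stationary measure of mass $M$ on the compact space $\Omega$. By Theorem \ref{th1}, $M\le m_c$ and this measure is carried by $\{e^{\ii\theta}Q_M\}$. Averaging the virial identity in time gives $2E(u)=\mathcal F(Q_M)$. The same identity for the standing wave gives $\mathcal F(Q_M)=2E(Q_M)$. So $u(t)$ minimises $E$ at mass $M$, and Theorem \ref{th1}(i) concludes the proof.
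\end{proof}

\section{Convergence to a single standing wave}\label{s7}

It remains to show that all elements of $\Omega$ have the same mass. We need two preparatory results.

\begin{lemma}\label{l:P}
Let $a$ be a radial admissible weight such that $a'(r)$ has a finite limit $a'(\infty)$. Then $P_a(\psi(t))$ converges as $t\to\infty$.
\end{lemma}

\begin{proof}
The vector field $\mathbf b_R(x):=\int_{\mathbb S^1}\ff'(e\cdot x/R)\,e\,\ud e$ is asymptotic to $2x/r$ at infinity. By \eqref{win} with $v=0$, the upper and lower limits of $\int\mathbf b_R\cdot j$ differ by at most $C/R$. The field $\nabla a-\frac12a'(\infty)\mathbf b_R$ is $O(r)$ at the origin and vanishes at infinity. Its integral against $j$ is therefore weakly continuous on bounded subsets of $H^1_\alpha$. This integral vanishes on $\Omega$ by Proposition \ref{p:att}, so it tends to zero along $\psi(t)$. Let $R\to\infty$.
\end{proof}

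The second result is a version of Lemma \ref{l:coer} for weights with bounded gradient, near a given standing wave of mass $m_0\in(0,m_c)$. As in Section \ref{s4}, we normalise $m_0=1$. For $m$ near $1$, set
\[
z_m:=\langle\chi,Q_m\rangle\,,\qquad\phi_m:=Q_m/z_m\,,\qquad V_m:=w*Q_m^2\,.
\]
For $\xi\perp\chi$, define
\begin{gather*}
\sigma[\xi]:=2Q_m\re\xi-\tfrac2m\re\langle Q_m,\xi\rangle\,Q_m^2\,,\\
T_1:=z_m\big(w*\sigma[\xi]-\langle\chi,(w*\sigma[\xi])\phi_m\rangle\big)-\langle\chi,V_m\xi\rangle\,.
\end{gather*}
Let $a$ be the weight \eqref{a}. Let $a_R$ be radial with $a_R'(0)=0$ and $a_R''=a''(r)\,\Theta(r/R)$. Here $\Theta$ is smooth, positive and non-increasing, with $\Theta=1$ on $[0,1]$ and $\Theta(s)=s^{-4}$ for $s\ge2$. We also put $a_\infty:=a$. For finite $R$, the weight $a_R$ is convex and Lemma \ref{l:P} applies to it. Consider the real quadratic form
\[
\mathcal Q_{R,m}[\xi]:=C_{a_R}[\xi]-\int a_R'V_m'\,|\xi|^2+2\re\langle T_1\phi_m,A_{a_R}\xi\rangle\,.
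\]

Uniformly in $R\ge1$, we have $D^2a_R\gtrsim\langle x\rangle^{-2}$, and $|\Delta^2a_R|\lesssim a_R'/r^3$ for $r\ge1$. By \eqref{far}, $-V_m'=(m+o(1))\,k/r$ at infinity, and $k/r\gtrsim r^{-2}$ there. So there is $R_1$, independent of $R$ and of $m$ near $1$, such that
\[
U_{R,m}:=-a_R'V_m'-\tfrac12\Delta^2a_R\ge a_R'\,\frac k{2r}\qquad\text{for }r\ge R_1\,.
\]
Define
\[
\mathcal Z_{R,m}[\xi]:=2\int D^2a_R(\nabla f)+\frac{|q|^2}\pi+\int_{r\le R_1}|\xi|^2+\int_{r>R_1}U_{R,m}|\xi|^2 .
\]
Then, uniformly in $R$ and $m$,
\begin{equation}\label{Z}
\mathcal Z_{R,m}[\xi]\gtrsim\|\langle x\rangle^{-1}\nabla f\|^2+|q|^2+\int\frac{k(\langle x\rangle)}{\langle x\rangle}|\xi|^2 .
\end{equation}

\begin{lemma}\label{l:lin}
There are $R<\infty$ and $c>0$ such that $\mathcal Q_{R,m}[\xi]\ge c\,\mathcal Z_{R,m}[\xi]$ whenever $|m-1|\le c$ and $\xi\in H^1_\alpha$, $\xi\perp\chi$.
\end{lemma}

\begin{proof}
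By Proposition \ref{p:rig}, Lemma \ref{l:coer} applies with $\phi=\phi_1$. Take a rapidly decaying $\xi\perp\chi$ and $u=z(\tau)\phi_1+\tau\xi$, where $z(\tau)>0$ is fixed by $\|u\|=1$. Then $\rho=Q_1^2+\tau\sigma[\xi]+O(\tau^2)$. Dividing by $\tau^2$ and letting $\tau\to0$, we get
\begin{equation*}\tag{a}
\mathcal Q_{\infty,1}[\xi]\ge N^2/40\,.
\end{equation*}
By truncation, (a) extends to all $\xi\perp\chi$ with $\mathcal Z_{\infty,1}[\xi]<\infty$.

By \eqref{hs}, the difference $\mathcal K_{R,m}:=\mathcal Q_{R,m}-\mathcal Z_{R,m}$ consists of three parts: an integral of $|\xi|^2$ over $r\le R_1$, the terms of $2\int(D^2a_R-I)(\nabla\xi)$ that contain $q\nabla G$, and the term with $T_1$.

If the lemma is false, there are $R_n\to\infty$, $m_n\to1$ and $\xi_n\perp\chi$ with
\[
\mathcal Z_{R_n,m_n}[\xi_n]=1\,,\qquad\mathcal Q_{R_n,m_n}[\xi_n]\le1/n\,.
\]
By \eqref{Z}, along a subsequence $q_n\to q$, and $f_n\rightharpoonup f$ in $H^1$ with the weight $\langle x\rangle^{-1}$. The limit $\xi=f+qG$ is orthogonal to $\chi$, and $\mathcal Z_{\infty,1}[\xi]\le1$ by lower semi-continuity. Each part of $\mathcal K$ passes to the limit, by local compactness and the exponential decay of $G$ and $Q_m$. So $\mathcal K_{\infty,1}[\xi]\le-1$. Thus $\xi\ne0$ and $\mathcal Q_{\infty,1}[\xi]\le0$, contradicting (a).
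\end{proof}

\begin{proposition}\label{p:one}
All elements of $\Omega$ have the same mass.
\end{proposition}

\begin{proof}
Extend the mass from $\Omega$ to a weakly continuous function $\widetilde m$ on a closed ball of $H^1_\alpha$ containing the orbit. If the claim fails, then $\widetilde m(\psi(t))$ has distinct lower and upper limits. Normalise to $1$ a value strictly between them, and fix $R$ as in Lemma \ref{l:lin}. There are a short interval $J$ around $1$ and time intervals $I_n=[t_n,t_n']$, $t_n\to\infty$, on which $\widetilde m(\psi(t))$ stays in $J$ and runs from one end of $J$ to the other. Below, $o(1)$ refers to $n\to\infty$, uniformly on $I_n$.

On $I_n$, the solution is weakly $o(1)$-close to the circle through $Q_{\widetilde m}$. At $u=e^{\ii\theta}Q_{m'}$ and $m=m'$, the function $|\langle Q_m,u\rangle|-m$ vanishes, and its $m$-derivative is $-\frac12$. The implicit function theorem gives a $C^1$ function $m(t)=\widetilde m(\psi(t))+o(1)$ with
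\begin{equation*}\tag{a}
|\langle Q_{m(t)},\psi(t)\rangle|=m(t)\,.
\end{equation*}
Write $\psi=z\phi_m+\xi$ with $z=\langle\chi,\psi\rangle$. Then $\xi\perp\chi$ and $\xi\rightharpoonup0$. The computation leading to \eqref{xi} applies with $V_*=V_m$ and $W=V-V_m$. Now $S=0$ by \eqref{sw}, so
\begin{equation*}\tag{b}
\ii\partial_t\xi=H\xi+V\xi+T\phi_m-\ii z\dot m\,\partial_m\phi_m\,.
\end{equation*}

We estimate the terms at a fixed time, where a constant phase rotation makes $z>0$. Let $\mathcal Z:=\mathcal Z_{R,m}[\xi]$, which is bounded. By (a),
\[
z/z_m=1-\re\langle Q_m,\xi\rangle/m+O\big(|\langle Q_m,\xi\rangle|^2\big)\,.
\]
Therefore $\rho-Q_m^2=\sigma[\xi]+\sigma'+|\xi|^2$, where
\[
\|\langle x\rangle^3\sigma[\xi]\|_*\lesssim\mathcal Z^{1/2},\qquad\|\langle x\rangle^3\sigma'\|_*\lesssim\mathcal Z\,,
\]
and both norms are also $o(1)$. Moreover,
\[
|\nabla w*|\xi|^2|(x)\lesssim\langle x\rangle^2\mathcal Z\,.
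\]
This follows from \eqref{Z}, using Sobolev's inequality for $|x-y|\le1$ and the bound $|w'(|x-y|)|\lesssim\langle x\rangle^2k(\langle y\rangle)/\langle y\rangle$ for $|x-y|\ge1$. As $T$ is insensitive to constants in $V$ and $W$, we deduce
\begin{equation*}\tag{c}
|\nabla W|\lesssim\langle x\rangle^2\mathcal Z^{1/2},\qquad|T-T_1|+|\nabla(T-T_1)|\lesssim\langle x\rangle^3\mathcal Z\,.
\end{equation*}

Next let $\Gamma=\langle Q_m,\psi\rangle$ and $\xi^\perp=\xi-\langle Q_m,\xi\rangle Q_m/m$, so that $\psi=\Gamma Q_m/m+\xi^\perp$. Differentiating (a) and using \eqref{sw}, we find
\[
\big(\tfrac12+o(1)\big)\dot m=\tfrac1m\im\big(\overline\Gamma\,\langle Q_m,W\psi\rangle\big)=\tfrac1m\im\big(\overline\Gamma\,\langle Q_m,(W-W(0))\,\xi^\perp\rangle\big)\,.
\]
Hence $|\dot m|\lesssim\mathcal Z$ by (c).

Now apply Lemma \ref{l:vir} to (b) with the weight $a_R$:
\begin{align*}
\frac{\ud}{\ud t}P_{a_R}(\xi)={}&\mathcal Q_{R,m}[\xi]+K_{a_R}(|\xi|^2)-\int\nabla a_R\cdot\big(\nabla w*(\sigma[\xi]+\sigma')\big)|\xi|^2\\
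&-2\re\big\langle A_{a_R}\big((T-T_1)\phi_m-\ii z\dot m\,\partial_m\phi_m\big),\xi\big\rangle\,.
\end{align*}
The second term is non-negative. The third is $o(1)\mathcal Z$ by Lemma \ref{l:w}(iii) and \eqref{Z}. The fourth is $o(1)\mathcal Z$ by (c), the bound on $\dot m$, the exponential decay of the profiles, and $\xi\to0$ in $L^2_{\rm loc}$. By Lemma \ref{l:lin}, for large $n$,
\[
|\dot m|\lesssim\mathcal Z\lesssim\frac{\ud}{\ud t}P_{a_R}(\xi)\qquad\text{on }I_n\,.
\]
Finally, $P_{a_R}(\xi)=P_{a_R}(\psi)+o(1)$, because $\phi_m$ is real and $\xi\rightharpoonup0$. Integrating over $I_n$,
\[
|J|\lesssim P_{a_R}(\psi(t_n'))-P_{a_R}(\psi(t_n))+o(1)\,.
\]
The right-hand side tends to zero by Lemma \ref{l:P}, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
By Propositions \ref{p:att} and \ref{p:one}, $\Omega\subset\{e^{\ii\theta}Q_m\}$ for a single $m\in[0,m_c]$. If $m=0$, take $\theta(t)=\omega_0t$. Otherwise $z(t)=\langle\chi,\psi(t)\rangle$ stays away from zero for large $t$, and we take for $\theta$ a continuous argument of $z$ at those times. In both cases, $\psi(t)-e^{\ii\theta(t)}Q_m\rightharpoonup0$ in $H^1_\alpha$. If $m>0$, the equation for $z$ and \eqref{sw} give
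\[
\dot\theta=1-\re\frac{\langle\chi,V\psi\rangle}z\;\longrightarrow\;1-\frac{\langle\chi,(w*Q_m^2)Q_m\rangle}{\langle\chi,Q_m\rangle}=\omega_m\,.
\]

Write the remainder as $f(t)+q(t)G$. Then $q(t)\to0$, and $f(t)$ is bounded in $H^1$ and tends to zero in $L^2_{\rm loc}$. Proposition \ref{p:esc}, with $R$ arbitrarily large, then gives
\[
\sup_{y\in\R^2}\int_{|x-y|\le1}|f(t)|^2\longrightarrow0\,.
\]
For a bounded family in $H^1(\R^2)$, this implies convergence to zero in $L^p$ for all $2<p<\infty$ \cite[Lemma I.1]{Li}. This proves \eqref{res}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The two inequalities follow from the weak lower semi-continuity of mass and energy. The limit of the local mass follows from \eqref{res}. By Lemma \ref{l:sw}, for $m'<m''\le m_c$,
\[
E(Q_{m'})>E(Q_{m''})+\omega_{m''}(m''-m')\ge E(Q_{m''})\,.
\]
So $m\mapsto E(Q_m)$ is strictly decreasing. If $\psi_0\to Q_{m_0}$, the first inequality gives $\limsup m\le m_0$, and the second gives $\liminf m\ge m_0$.
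\end{proof}

\begin{thebibliography}{99}

\bibitem{ABCT} R.~Adami, F.~Boni, R.~Carlone, and L.~Tentarelli, \emph{Ground states for the planar NLSE with a point defect as minimizers of the constrained energy}, Calc. Var. Partial Differential Equations 61 (2022).

\bibitem{AGHH} S.~Albeverio, F.~Gesztesy, R.~H{\o}egh-Krohn, and H.~Holden, \emph{Solvable Models in Quantum Mechanics}, 2nd ed., AMS Chelsea, 2005.

\bibitem{BBL} R.~Benguria, H.~Brezis, and E.~H.~Lieb, \emph{The Thomas--Fermi--von Weizs\"acker theory of atoms and molecules}, Comm. Math. Phys. 79 (1981).

\bibitem{CFN} C.~Cacciapuoti, D.~Finco, and D.~Noja, \emph{Failure of scattering for the NLSE with a point interaction in dimension two and three}, Nonlinearity 36 (2023).

\bibitem{Ch} S.~Chatterjee, \emph{Invariant measures and the soliton resolution conjecture}, Comm. Pure Appl. Math. 67 (2014).

\bibitem{CM} S.~Cuccagna and M.~Maeda, \emph{On stability of small solitons of the 1-D NLS with a trapping delta potential}, SIAM J. Math. Anal. 51 (2019).

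\bibitem{CTR} P.~Cudazzo, I.~V.~Tokatly, and A.~Rubio, \emph{Dielectric screening in two-dimensional insulators: implications for excitonic and impurity states in graphane}, Phys. Rev. B 84 (2011).

\bibitem{DP} P.~Deift and J.~Park, \emph{Long-time asymptotics for solutions of the NLS equation with a delta potential and even initial data}, Int. Math. Res. Not. (2011).

\bibitem{FN} D.~Finco and D.~Noja, \emph{Blow-up and instability of standing waves for the NLS with a point interaction in dimension two}, Z. Angew. Math. Phys. 74 (2023).

\bibitem{FH} R.~Froese and I.~Herbst, \emph{Exponential bounds and absence of positive eigenvalues for $N$-body Schr\"odinger operators}, Comm. Math. Phys. 87 (1982).

\bibitem{FGI} N.~Fukaya, V.~Georgiev, and M.~Ikeda, \emph{On stability and instability of standing waves for 2d-nonlinear Schr\"odinger equations with point interaction}, J. Differential Equations 321 (2022).

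\bibitem{FOR} N.~Fukaya, Y.~Osada, and M.~Rastrelli, \emph{Standing waves for defocusing nonlinear Schr\"odinger equations with point interaction}, arXiv:2605.06038.

\bibitem{GMS} V.~Georgiev, A.~Michelangeli, and R.~Scandone, \emph{Standing waves and global well-posedness for the 2d Hartree equation with a point interaction}, Comm. Partial Differential Equations 49 (2024). Numbering as in arXiv:2204.05053.

\bibitem{Gr} G.~M.~Graf, \emph{Asymptotic completeness for $N$-body short-range quantum systems: a new proof}, Comm. Math. Phys. 132 (1990).

\bibitem{HJW} A.~Hassell, Q.~Jia, and X.~Wu, \emph{Scattering in spacetime cones for the nonlinear Schr\"odinger equation}, arXiv:2610.29265.

\bibitem{IR} M.~Ikeda and G.~de Paula Ramos, \emph{Ground states of the defocusing nonlinear Schr\"odinger equation with a point interaction in dimensions 2 and 3}, arXiv:2605.21126.

\bibitem{KKO} K.~Kim, S.~Kwon, and S.-J.~Oh, \emph{Soliton resolution for equivariant self-dual Chern--Simons--Schr\"odinger equation in weighted Sobolev class}, Amer. J. Math. (2025).

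\bibitem{KK} A.~I.~Komech and A.~A.~Komech, \emph{Global attractor for a nonlinear oscillator coupled to the Klein--Gordon field}, Arch. Ration. Mech. Anal. 185 (2007).

\bibitem{LL} E.~Lenzmann and M.~Lewin, \emph{Dynamical ionization bounds for atoms}, Anal. PDE 6 (2013). Numbering as in arXiv:1207.6898.

\bibitem{Li} P.-L.~Lions, \emph{The concentration-compactness principle in the calculus of variations. The locally compact case, part 2}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 1 (1984).

\bibitem{MM} Y.~Martel and F.~Merle, \emph{Asymptotic stability of solitons for subcritical generalized KdV equations}, Arch. Ration. Mech. Anal. 157 (2001).

\bibitem{Na} K.~Nakanishi, \emph{Energy scattering for nonlinear Klein--Gordon and Schr\"odinger equations in spatial dimensions 1 and 2}, J. Funct. Anal. 169 (1999).

\bibitem{T07} T.~Tao, \emph{A (concentration-)compact attractor for high-dimensional non-linear Schr\"odinger equations}, Dyn. Partial Differ. Equ. 4 (2007).

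\bibitem{T08} T.~Tao, \emph{A global compact attractor for high-dimensional defocusing non-linear Schr\"odinger equations with potential}, Dyn. Partial Differ. Equ. 5 (2008).

\end{thebibliography}

\end{document}
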